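\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\sm{\smallsetminus}
\def\wt{\widetilde}
\def\pt{\mathrm{pt}}
\DeclareMathOperator\SW{SW}
\DeclareMathOperator\Int{int}

\begin{document}

\title[Infinite families of Brunnian exotic surface links]{Infinite families of Brunnian exotic surface links\\ in the 4--ball and the 4--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any number $n\ge2$ of components and any choice of genera, we construct infinitely many pairwise exotic Brunnian surface links in the 4-ball. This solves two problems of Hayden, Kjuchukova, Krishna, Miller, Powell and Sunukjian. We also construct infinitely many pairwise exotic Brunnian links of closed oriented surfaces in the 4-sphere. Here the number of components and the genera are again arbitrary, provided that one genus is at least a universal constant.
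\end{abstract}

\maketitle

\section{Introduction}

We show that exotic Brunnian linking of surfaces occurs in infinite families, both in $B^4$ and in $S^4$. A \emph{surface link} in $B^4$ is a smooth, compact, oriented, properly embedded surface, each of whose components has one boundary circle. A surface link in $S^4$ is a smooth, closed, oriented, embedded surface. Two surface links form an \emph{exotic pair} if they are topologically ambiently isotopic (rel.\ boundary, if there is one), while no diffeomorphism of the ambient manifold takes one to the other.

\begin{definition*}\leavevmode
\begin{enumerate}[label=\alph*)]
\item A surface link in $B^4$ is \emph{unlinked} if it is smoothly isotopic to a pushed-in Seifert surface for an unlink. A surface link in $S^4$ is \emph{unlinked} if its components bound disjoint smooth handlebodies.
\item A surface link is \emph{Brunnian} if all its proper sublinks are unlinked.
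\end{enumerate}
\end{definition*}

For each $n\geq2$, Hayden, Kjuchukova, Krishna, Miller, Powell and Sunukjian \cite{HKKMPS} found in $B^4$ an exotic pair of Brunnian links of $n$ disks, and an infinite exotic family of Brunnian links with genera $(1,0,\dots,0)$. For $n=2$ they found infinite families for all genera except $(0,0)$. Their first two open problems ask for arbitrary genera and for infinitely many disk links. We solve both.

\begin{theorem}\label{thm:ball}
Let $n\ge2$ and $g_1,\dots,g_n\ge0$. There is an infinite family of pairwise exotic $n$--component Brunnian surface links in $B^4$ whose components have genera $g_1,\dots,g_n$.
\end{theorem}

Our starting point is the work of Guth--Hayden--Kang--Park \cite{GHKP}, who used Gompf's infinite order cork \cite{Gom17} to distinguish infinitely many Whitehead doubled disks. Our links are satellites of such disks. The pattern consists of disks and bands, and the bands spiral many times around a curve that becomes trivial when any component is deleted. The spirals make the branched double cover embed in a Stein domain, where the cork twist becomes knot surgery. As in \cite{GHKP}, we control boundary diffeomorphisms by the invertible cobordism method of Akbulut--Ruberman \cite{AR}. Kawauchi's imitations \cite{Kaw} allow us to do so within the class of Brunnian links.

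\subsection{Exotic closed surfaces}
The closed exotic links in \cite{HKKMPS}, and the closed Brunnian ones of Malech \cite{Mal}, lie in 4-manifolds with $b_2>0$. In $S^4$ there are infinite exotic families of nonorientable surfaces \cite{FKV,Miy}, and the orientable case is recorded as an open question in \cite{HKKMPS}. A recent preprint \cite{Ope} announces a smoothly knotted 2-sphere with infinite cyclic group, which would give an orientable exotic pair. We have not examined that preprint and do not use it.

\begin{theorem}\label{thm:sphere}
There is a constant $g_0$ with the following property. Let $n\ge1$ and $g_1,\dots,g_n\ge0$, with $\max_i g_i\ge g_0$. Then there is an infinite family of pairwise exotic $n$--component Brunnian surface links in $S^4$ whose components have genera $g_1,\dots,g_n$.
\end{theorem}

For $n=1$ this gives infinite exotic families of connected orientable surfaces in $S^4$, in every sufficiently large genus.

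To prove Theorem~\ref{thm:sphere}, we place Gompf's cork in $S^4$ and build a link in its complement with a branched cover $X\# s(S^1\times S^3)$, where $X$ is symplectic and detects the twist. The wrinkling theorem of Eliashberg--Mishachev \cite{EM} yields such a cover with an immersed branch surface. We then add tubes to make this surface embedded and Brunnian. The tubes can be routed so that their only effect on the cover is to cancel $S^1\times S^3$ summands. A family of symplectic covers branched along a bounded number of tori supplies as many summands as we need.

\subsection{Open problems}
Theorem~\ref{thm:ball} covers all genera, but Theorem~\ref{thm:sphere} does not, and its proof gives no numerical value for $g_0$.
\begin{enumerate}
\item Can one take $g_0=0$? Our way of removing double points creates genus, so it does not produce links of spheres.
\item Can the links in Theorem~\ref{thm:sphere} be chosen topologically unlinked?
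\end{enumerate}

\subsection{Organization}
Section~\ref{sec:background} collects background. Section~\ref{sec:genera} constructs the links in $B^4$, and Section~\ref{sec:absolute} completes the proof of Theorem~\ref{thm:ball}. Section~\ref{sec:covers} develops three constructions of branched covers, which Section~\ref{sec:closed} combines to prove Theorem~\ref{thm:sphere}.

\subsection{Conventions}
Everything is smooth unless we say otherwise. Tubular neighborhoods are denoted by $\nu$. We use without comment Cerf's theorem that every diffeomorphism of $S^3$ extends over $B^4$.

\section{Background on cork twists and Stein domains}\label{sec:background}

\subsection{Gompf's twist}
Let $P$ be the exterior of the figure-eight knot, let $E=I\times P$, and let $\mu$ be a meridian in $\{1\}\times\Int P$. Attaching a 2-handle to $E$ along $\mu$ gives $B^4$ if the framing is $0$. It gives a contractible manifold $C$ if the framing is $-1$. Let $f$ be the diffeomorphism of $I\times\partial P$ that rotates $\partial P$ once in the longitudinal direction as we cross $I$. We extend $f$ by the identity over any 3-manifold containing $I\times\partial P$.

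Write $a$ and $b$ for the two circle factors of $T^2$, placed in different tori $T^2\times\pt\subseteq\partial(T^2\times D^2)$ and given their product framings. Let $N$ be $T^2\times D^2$ with $(-1)$--framed 2-handles attached along two parallel copies of $a$. Let $K_k$ be the twist knot with Alexander polynomial $\Delta_k(t)=1-k(t-2+t^{-1})$.

\begin{theorem}[Gompf {\cite[Section 2]{Gom17}}]\label{thm:gompf}
There is an embedding $E\subseteq N$ that meets $\partial N$ in $\nu\mu=\nu b$ and matches the $0$--framing with the product framing. Cutting $N$ along $I\times\partial P$ and regluing by $f^k$ performs knot surgery on $T^2\times0$ with the knot $K_k$. In particular, $C$ embeds in any elliptic surface $E(m)$, near a fiber and three vanishing disks, so that twisting by $f^k$ is knot surgery on that fiber.
\end{theorem}

\begin{theorem}[Naylor--Schwartz \cite{NS}]\label{thm:NS}
For every $k$, the twisted double $S^4_k=C\cup_{f^k}-C$ is diffeomorphic to $S^4$.
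\end{theorem}

We regard $C$ as a subset of $S^4=S^4_0$. By Theorem~\ref{thm:NS}, any 4-ball in $S^4$ that contains $C$ remains a 4-ball after twisting.

\subsection{A numerical invariant}
Let $M$ be a closed oriented 4-manifold with $b^+>1$. For each spin$^c$ structure, the Seiberg--Witten invariant is a homomorphism $\Lambda^*H_1(M)\otimes\Z[U]\to\Z$, and only finitely many of these are nonzero. Let $h(M)$ be the largest nonnegative integer that generates the image of one of them, where we allow every orientation with $b^+>1$. This is an unoriented diffeomorphism invariant.

\begin{lemma}\label{lem:SW}
Let $X$ be a closed symplectic 4-manifold with $b^+>1$. Let $T_1,T_2$ be regular fibers of disjoint cusp neighborhoods, both nonzero in $H_2(X;\mathbb Q)$. Let $X_k$ be obtained by knot surgery with $K_k$ on both tori. Then for each $s\ge0$,
\[h\big(X_k\#s(S^1\times S^3)\big)\longrightarrow\infty\quad\text{as }|k|\to\infty.\]
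\end{lemma}

\begin{proof}
Record the invariants of the zero-dimensional moduli spaces as an element $\SW_X$ of the integral domain $\Z[H^2(X)/\mathrm{torsion}]$. It is nonzero by Taubes \cite{Tau94}. The knot surgery formula (\cite{FS}; see \cite{Tau01} for arbitrary fundamental group) gives
\[\SW_{X_k}=\SW_X\cdot\Delta_k(t_1^2)\Delta_k(t_2^2),\]
where $t_i\neq1$ is dual to $T_i$. This is a quadratic polynomial in $k$ with nonzero leading term. Each coefficient is a sum over at most $|\mathrm{Tors}\,H^2(X)|$ spin$^c$ structures. The case $s=0$ follows.

Let $\gamma$ be the new circle in $M\#(S^1\times S^3)$, and let $x\in\Lambda^*H_1(M)\otimes\Z[U]$. The invariant of the sum on $x\gamma$ equals that of $M$ on $x$, up to sign \cite[Section 2]{OS}. The invariant of the sum on $x$ vanishes, because reflecting both factors of $S^1\times S^3$ fixes $x$ and reverses the homology orientation. So adding a summand does not change the images of the homomorphisms.
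\end{proof}

\subsection{Stein domains}
Call a framed link in the boundary of a Stein domain \emph{admissible} if it is Legendrian and carries its contact framing. Attaching a 2-handle along a Legendrian knot, with any framing smaller than the contact framing, gives another Stein domain \cite{Eli,Gom98}. Admissible links away from the knot remain admissible.

Let $T_0$ be $T^2$ minus an open disk disjoint from the two circle factors. Put $Y=T_0\times D^2$, and give $c=\partial T_0\times0$ its product framing.

\begin{lemma}\label{lem:stein}\leavevmode
\begin{enumerate}[$(i)$]
\item $T^2\times D^2$ has a Stein structure for which $a\cup b$ is admissible.
\item $Y$ has a Stein structure for which $a\cup b\cup c$ is admissible, after isotopy.
\item Suppose that neighborhoods of two components of an admissible link are glued by an orientation-reversing map that respects the framings. The result is a Stein domain, and the other components remain admissible.
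\end{enumerate}
Parallel copies of components may be added to any admissible link.
\end{lemma}

\begin{proof}
For $(i)$, take the disk cotangent bundle of $T^2$, where $a$ and $b$ are conormal lifts. In its standard handle decomposition, the 2-handle has a cotangent fiber as cocore. Deleting this handle leaves $Y$, with attaching circle $c$. Thus the contact framing of $c$ exceeds the product framing by one, and one stabilization gives $(ii)$.

The gluing in $(iii)$ is a round 1-handle attachment (compare \cite{Ada}). It amounts to a 1-handle, followed by a 2-handle along the connected sum of the two knots, with the sum of their framings. The contact framing of the Legendrian connected sum is larger than this by one. Finally, Legendrian push-offs provide parallel copies.
\end{proof}

\section{Surface links of arbitrary genera}\label{sec:genera}

Fix $n\ge2$ and $g_1,\dots,g_n\ge0$. We construct a Brunnian link $\Sigma$ in a 4-ball $B$ such that the nonzero powers of $f$ extend over $(B,\Sigma)$ topologically, but not smoothly.

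\subsection{A decomposition of the 4-ball}
In the usual diagram of $Y$, the two dotted circles and $c$ form the Borromean rings, and $a,b$ are meridians of the dotted circles. Attach 2-handles along $a$ and $b$ with framings $e$ and $0$. The result is a 4-ball in which $c$ is a $0$--framed unknot, so it can serve as a 2-handle with attaching circle $c$. When $e=0$, the cocores of the two small handles form the Bing double of the cocore of the large one.

Apply this with $e=-1$ to the $0$--framed handle on $\mu$. We get a 4-ball
\[B=E\cup Y_0\cup h_0\cup H,\]
where $Y_0$ is a copy of $Y$, and $h_0$ and $H$ are attached along its curves $a$ and $b$. Let $D$ be the cocore of $H$, a Whitehead doubled disk as in \cite{GHKP}. The curve $\mu=c$ normally generates $\pi_1(E)$ and is null-homotopic in $Y_0\cup h_0\simeq S^1$. Hence $\pi_1(B\sm D)\cong\Z$.

Now apply the decomposition $n-1$ times with $e=0$, always to the handle attached along $b$. This gives
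\[H=Y_1\cup\dots\cup Y_{n-1}\cup h_1\cup\dots\cup h_n.\]
The solid tori $V_i=h_i\cap\partial B$ form an iterated Bing double inside $V=H\cap\partial B$.

\begin{lemma}\label{lem:arcs}
There are disjoint arcs $\rho_i$ from $V_i$ to $\partial V$, with interiors outside all the $V_j$, and a meridian $m$ of $V$ missing their ends, with the following property. For each $j$, the curve $m$ bounds a disk $\delta_j\subseteq V$ disjoint from $V_i\cup\rho_i$ for all $i\ne j$.
\end{lemma}

\begin{proof}
We induct on $n$, the case of one concentric solid torus being trivial. Let $V_1\cup V'$ be the first Bing double, so that $V_2,\dots,V_n\subseteq V'$. There are disjoint meridian disks $\delta_1,\delta'$ of $V$ such that $\delta_1$ misses $V'$, while $\delta'$ misses $V_1$ and meets $V'$ in two meridian disks. They cut $V$ into two halves, each containing one clasp. In the first half choose arcs $\rho_1,\rho'$ from $V_1,V'$ to $\partial V$. Slide $\partial\delta_1$ and $\partial\delta'$ along the second half of $\partial V$ to a common meridian $m$.

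Apply the inductive hypothesis in $V'$. Place the ends of the arcs next to $\rho'$, and place the meridian in the half of $\partial V'$ that misses $\rho'$. Prolong the arcs by parallel copies of $\rho'$. For $j\ge2$, obtain $\delta_j$ from $\delta'$ by replacing the two disks $\delta'\cap V'$ with parallel copies of the $j$th disk in $V'$, their boundaries slid along that half of $\partial V'$.
\end{proof}

\subsection{Construction of the link}
In each $h_i$ take two oppositely oriented parallel copies of the cocore. Join them by a short untwisted band in $V_i$. This gives a boundary parallel disk, split from the others. Add $2g_i$ small bands in $V_i$ to make it an unknotted surface of genus $g_i$. Together these surfaces form an unlinked surface link. Denote all of its bands by $\beta_1,\dots,\beta_l$.

Take parallel copies $b_1,\dots,b_l\subseteq\partial Y_0$ of the attaching circle of $H$. In $\partial B$ we may regard them as copies of $m$ lying just outside $V$. Let $U_1,\dots,U_l$ be disjoint neighborhoods of them. If $\beta_s\subseteq V_i$, drag a finger of $\beta_s$ along $\rho_i$ and then into $U_s$. We keep the fingers away from the annuli that join the $U_s$ to $\partial V$. The core of $\beta_s$ now meets $U_s$ in a short boundary parallel arc $\alpha_0$.

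Identify $U_s$ with a standard neighborhood of the zero section in $J^1(S^1)$, preserving orientation and framing. We take $\alpha_0$ to be Legendrian, with a cusp-free front. For $r>0$, let $\alpha_r$ be a Legendrian arc with the same ends and a cusp-free front that spirals upward $r$ times around $S^1$ and then descends, making $r$ crossings. All strands point in the same direction, so these crossings are positive.

If a thickened disk is attached to $U_s$ along the framing longitude, then $r$ Reidemeister I moves take $\alpha_r$ to $\alpha_0$ in the resulting 3-ball. Reroute $\beta_s$ along $\alpha_r$, with the twisting for which this isotopy restores the original band. The writhe count shows:
\begin{equation}\label{eq:gain}
\text{rerouting raises the contact framing by $r$ relative to the framing of the band.}
\end{equation}
A similar device for raising framings appears in \cite{AY}. Reroute all the bands, for an $r$ to be chosen below, and call the resulting surface link $\Sigma$. Its components have genera $g_1,\dots,g_n$. It lies in a tubular neighborhood of $D$ that misses the support of $f$.

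\begin{proposition}\label{prop:brunnian}
The link $\Sigma$ is Brunnian. Every $f^k$ extends to a homeomorphism of $B$ that is the identity near $\Sigma$.
\end{proposition}

\begin{proof}
Delete the $j$th component. By Lemma~\ref{lem:arcs}, the longitudes of the $U_s$ bound disjoint parallel copies of $\delta_j$ that miss the remaining disks and bands. So all the reroutings can be undone by an isotopy, and the sublink is unlinked.

Extend $f^k$ to a diffeomorphism of $B$. It takes $D$ to a disk with the same boundary, whose complement also has fundamental group $\Z$. Any two such disks are topologically ambiently isotopic rel.\ boundary \cite[Theorem 1.2]{CP}. Hence $f^k$ extends to a homeomorphism preserving $D$. By uniqueness of normal bundles \cite[Section 9.3]{FQ}, we may take it to be the identity on the chosen tubular neighborhood, as in \cite[Lemma 2.1]{HKKMPS}.
\end{proof}

\begin{proposition}\label{prop:relative}
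If $r$ is large, then no $f^k$ with $k\ne0$ extends to a diffeomorphism of $(B,\Sigma)$.
\end{proposition}

\begin{proof}
Let $B'=E\cup Y_0\cup h_0\cup Y_1\cup\dots\cup Y_{n-1}$. Consider first the double cover of $B$ branched along the $2n$ cocore disks. The attaching circles of $h_1,\dots,h_n$ generate $H_1(B')$, and each links exactly two of the disks. So the cover is trivial over $B'$. Over $h_i$ it is $(\text{annulus})\times D^2$. The cover therefore consists of two copies of $B'$, glued along the framed attaching regions of $h_1,\dots,h_n$. The double cover $W$ of $B$ branched along $\Sigma$ is obtained by adding one 2-handle for each band. This handle is attached along the preimage of the core, and is framed by the preimage of the band.

Enlarge both copies of $E$ to $N$, using Theorem~\ref{thm:gompf}. To each $N$ attach a $(-1)$--framed handle along another copy of $b$, and a handle with very negative framing along $\pt\times\partial D^2$. Each torus $T^2\times0$ now lies in a cusp neighborhood and has a dual sphere. Call the enlarged manifold $W^+$.

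Without the handles coming from bands, $W^+$ is a Stein domain by Lemma~\ref{lem:stein}, and both lifts of every $b_s$ are admissible. We may thus take the lifts of the $U_s$ to be standard neighborhoods, with the coordinates chosen above. For $r=0$, make the preimages of the cores Legendrian by an isotopy that keeps the arcs $\alpha_0$ fixed and keeps the rest outside these neighborhoods. Replacing $\alpha_0$ by $\alpha_r$ raises each contact framing by $2r$ relative to the handle framing, by \eqref{eq:gain}. Hence $W^+$ is Stein for large $r$.

By Lisca--Mati\'c \cite{LM}, $W^+$ embeds in a closed K\"ahler surface $X$ with $b^+>1$. Let $\wt f$ be the lift of $f$ to $\partial W$ supported in the two copies of $I\times\partial P$. Regluing $W\subseteq X$ by $\wt f^k$ gives the manifold $X_k$ of Lemma~\ref{lem:SW}. If $f^k$ extends over $(B,\Sigma)$, then one of the two lifts of the extension restricts to $\wt f^k$. It follows that $X_{jk}\cong X$ for all $j$, and Lemma~\ref{lem:SW} forces $k=0$.
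\end{proof}

\section{Infinitely many exotic surface links}\label{sec:absolute}

Let $L=\partial\Sigma$. We now change $L$ by an invertible concordance that is trivial on every proper sublink.

Kawauchi \cite{Kaw} proved that every link in $S^3$ has an almost identical imitation with hyperbolic exterior. Deleting any one component from such an imitation gives the same link as deleting the corresponding component from the original. Apply this to the split union of $L$ and an unknot. We obtain an unknot $\eta\subseteq S^3\sm L$ such that $L\cup\eta$ is hyperbolic and $\eta$ is split from every proper sublink of $L$.

Let $J$ be a doubly slice hyperbolic knot, such as $9_{46}$. There is a concordance from the unknot to $J$ that can be followed by a second concordance to give the product \cite{Sum}. In $S^3\times I$, replace $\nu\eta\times I$ by the exterior of the first concordance, exchanging meridian and longitude. The result $\mathcal U$ is again $S^3\times I$, and it contains $L\times I$ as a concordance from $L$ to a link $L'$.

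\begin{lemma}\label{lem:concordance}\leavevmode
\begin{enumerate}[$(i)$]
\item The pair $(\mathcal U,L\times I)$ can be followed by another concordance to give a product.
\item For each proper sublink $L_0\subset L$, the pair $(\mathcal U,L_0\times I)$ is a product.
\item A finite index subgroup $\mathcal T\le\pi_0\mathrm{Diff}(S^3,L')$ consists of classes that extend to diffeomorphisms of $(\mathcal U,L\times I)$ equal to the identity on the lower boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, repeat the construction with the second concordance. For $(ii)$, the link $L_0$ lies in a 3-ball missing $\eta$. The product of this ball with $I$ is a thickened arc in $\mathcal U\cong S^3\times I$, and all such arcs are standard.

The exterior of $L'$ is the union of the hyperbolic exteriors of $L\cup\eta$ and $J$ along the torus $\partial\nu\eta$. The twists along this torus therefore generate a subgroup $\mathcal T$ of finite index \cite{Joh}. Such a twist extends over $\mathcal U$ as a product, supported near $\partial\nu\eta\times I$. On the lower boundary it is isotopic to the identity rel.\ $L$, by rotating the solid torus $\nu\eta$. This proves $(iii)$.
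\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Set $(B_k,\Sigma_k)=(B,\Sigma)\cup_{f^k}(\mathcal U,L\times I)$, and identify $B_k$ with $B^4$ rel.\ boundary. The links $\Sigma_k$ have boundary $L'$ and the required genera. They are Brunnian by Proposition~\ref{prop:brunnian} and Lemma~\ref{lem:concordance}$(ii)$. By Proposition~\ref{prop:brunnian}, the pairs are homeomorphic rel.\ boundary. The Alexander trick then shows that the links are topologically isotopic rel.\ boundary.

Suppose that infinitely many of the pairs admit diffeomorphisms to one fixed $(B_i,\Sigma_i)$. Two of these, with indices $j\ne k$, have boundary restrictions in the same coset of $\mathcal T$. By Lemma~\ref{lem:concordance}$(iii)$, the pairs $(B_j,\Sigma_j)$ and $(B_k,\Sigma_k)$ are diffeomorphic rel.\ boundary. Attaching the inverse concordance, we find that $f^{k-j}$ extends over $(B,\Sigma)$. This contradicts Proposition~\ref{prop:relative}. So each diffeomorphism type occurs for finitely many $k$, and an infinite subfamily is pairwise exotic.
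\end{proof}

\section{Branched covers of the 4-sphere}\label{sec:covers}

A \emph{simple covering} is a map $p\colon M\to S^4$ from a closed oriented 4-manifold with the following properties. It is an orientation-preserving local diffeomorphism away from a closed orientable surface $R$. Along $R$ it is modeled on $(x,z)\mapsto(x,z^2)$. The immersion $p|_R$ has only transverse double points, called \emph{nodes}. We call $F=p(R)$ the \emph{branch surface}.

Each meridian of $F$ acts on the sheets by a transposition, and the two transpositions at a node are disjoint. The surface $F$ and this action determine $M$. A component of $F$ will mean the image of a component of $R$.

\subsection{Adding tubes}
Let $\Lambda\subseteq B^3$ be an oriented link with $t\le4$ components, each unknotted. Suppose that a ball $Q=B^3\times[-1,1]$ meets the oriented surface $F$ in $2t$ individually unknotted disks, which lie near the two ends and have boundary $\partial(\Lambda\times[-1,1])$. Suppose also that the $t$ transpositions at each end are disjoint. Replacing the disks by $\Lambda\times[-1,1]$ is called adding a \emph{tube of weight $t$}.

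We think of $Q$ as a neighborhood of two small balls and an arc joining them. We may reroute this arc by inserting an element of $\pi=\pi_1(S^4\sm F)$. When $\Lambda$ is the unknot, this is an ordinary orientable 1-handle, and the result depends only on the homotopy class of the arc \cite{Boy}. Tubes whose cross-section contains a Hopf link will remove nodes in pairs, an idea that goes back to Iori--Piergallini \cite{IP}.

\begin{lemma}\label{lem:tubes}
Let $p\colon M\to S^4$ be a connected simple covering of degree $d\ge24$. Partition the components of $F$ into nonempty sets $F_1,\dots,F_n$, and let $N_j\le\pi$ be normally generated by the meridians of $F_j$. Suppose we are given tubes of total weight $t$ and loops $\ell_1,\dots,\ell_t$ in $M$. Then the tubes can be rerouted by elements of $N_1\cap\dots\cap N_n$ so that the tubed surface is the branch surface of a simple covering, obtained from $M$ by surgery on loops homotopic to $\ell_1,\dots,\ell_t$.
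\end{lemma}

\begin{proof}
Number the points of a regular fiber, which we call sheets, and put $\Gamma=\pi_1(M)$. An element of $\pi$ determines a permutation of the sheets, together with a homotopy class of paths in $M$ from each sheet to its image. These data form a quotient group $\mathcal G$ of $\pi$. A meridian gives a \emph{reflection}: it exchanges two sheets along mutually inverse paths, and its other lifts are null-homotopic loops.

We claim that $\mathcal G$ contains every possible reflection, and that all of them are conjugate. Choose $d-1$ meridians whose transpositions form a spanning tree on the sheets. Use their paths to identify path classes with elements of $\Gamma$. Then $S_d\le\mathcal G\le\Gamma\wr S_d$. Write $r_{ij}(\gamma)$ for the reflection with path $\gamma$ from $i$ to $j$. The set $\Gamma_0=\{\gamma: r_{ij}(\gamma)\in\mathcal G\}$ does not depend on $(i,j)$. It is a subgroup, because
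\[r_{21}(\gamma)=r_{12}(\gamma^{-1}),\qquad r_{23}(\delta)\,r_{12}(\gamma)\,r_{23}(\delta)=r_{13}(\gamma\delta).\]
Meridians generate $\pi$, so $\mathcal G\le\Gamma_0\wr S_d$. Every loop in $M$ can be pushed off $p^{-1}(F)$, so $\Gamma_0=\Gamma$. The second identity, with $\gamma=1$, gives conjugacy. This proves the claim.

It follows that each $N_j$ maps onto $\mathcal G$. Hence the image of $\bigcap N_j\supseteq[N_1,[N_2,\dots]]$ contains the $n$th term of the lower central series of $\mathcal G$. Since $\mathcal G$ has cyclic abelianization, this term contains $[\mathcal G,\mathcal G]$. So the image contains every product of an even number of reflections.

Now consider one tube, and let its arc pass through the base point. The disks at one end single out at most eight sheets $i_1,i_2,\dots$, grouped in pairs. The corresponding disks at the other end single out sheets $j_1,j_2,\dots$. Choose arbitrary paths $\xi_q$ from $i_q$ to $j_q$. As $d\ge24$, there are distinct spare sheets $k_q$, different from all these. Take reflections exchanging each $i_q$ with $k_q$, followed by reflections exchanging each $k_q$ with $j_q$, with paths that compose to $\xi_q$. Their product comes from an element of $\bigcap N_j$. Insert this element into the arc.

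The transpositions at the two ends now agree, so the covering extends over the tubed surface. Over $Q$, each component of $\Lambda$ accounts for one two-sheeted piece, and all other pieces are trivial. Before tubing, this piece is the double cover of a 4-ball branched along two split trivial disks, namely $S^1\times B^3$. Afterwards it is branched along $(\text{unknot})\times[-1,1]$, and is $D^2\times S^2$. So $M$ changes by surgery on one loop for each component of $\Lambda$. This loop runs once along each of two paths $\xi_q$, and is otherwise independent of our choices. We can therefore give it any homotopy class. Do this for all the tubes, keeping the arcs disjoint by general position.
\end{proof}

\subsection{Symplectic covers branched along few tori}
Let $\Pi$ be a pair of pants with oriented boundary $\gamma_1\cup\gamma_2\cup\gamma_3$. Let $S$ be its double, with reflection $\iota$. The quotient of $S\times S$ by $\iota\times\iota$ is the double of $\Pi\times\Pi$. The quotient map is branched along the nine disjoint tori $T_{ij}=\gamma_i\times\gamma_j$. We call four of these tori \emph{special}, and mark a circle on each:
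\[\gamma_1\times\pt\subseteq T_{11},\quad \gamma_2\times\pt\subseteq T_{22},\quad \pt\times\gamma_1\subseteq T_{21},\quad \pt\times\gamma_2\subseteq T_{12}.\]

The next lemma is a variant of the fact that Nash's homotopy spheres \cite{Nas} are standard \cite{Akb}. Baykur \cite{Bay} uses that fact, with punctured tori in place of $\Pi$, to obtain a symplectic double cover of $S^4$ branched along a torus.

\begin{lemma}\label{lem:S4}
Surger the double of $\Pi\times\Pi$ along the special tori, so as to kill the product push-offs of the marked circles. The result is $S^4$.
\end{lemma}

\begin{proof}
The double bounds $\Pi\times\Pi\times I$. Give $\Pi$ one 0-handle and two 1-handles, with $\gamma_1$ and $\gamma_2$ each running once over its own 1-handle. Then $\Pi\times\Pi\times I$ has one 0-handle, four 1-handles and four 2-handles. Each special torus meets the belt sphere of its own 2-handle once, and misses the other three.

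Each surgery is realized by a 5-dimensional round handle. This consists of a new 2-handle along the marked circle and a 3-handle along the compressed torus. The 3-handles cancel the old 2-handles. The marked circles miss the old 2-handles and run once over distinct 1-handles, so the new 2-handles cancel the 1-handles. What remains is $B^5$.
\end{proof}

Choose a closed 1-form $\theta$ on $S$ with integral periods, which is nowhere zero along the $\gamma_i$ and has periods $1,1,-2$ on them. Let $\theta_1,\theta_2$ be its two pullbacks to $S\times S$, and let $\omega$ be a product symplectic form. For small $\epsilon>0$, the forms $\omega_\pm=\omega\pm\epsilon\,\theta_1\wedge\theta_2$ are symplectic. Both make every $T_{ij}$ symplectic, with equal areas and opposite orientations.

\begin{proposition}\label{prop:tori}
For every odd $q\geq1$ there is a connected symplectic 4-manifold $G_q$ and a simple covering $G_q\to S^4$ of degree $4q$, branched along at most $26$ disjoint embedded tori. Moreover, $G_q$ contains two symplectic tori of square zero that map diffeomorphically onto disjoint tori in the complement of the branch surface.
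\end{proposition}

\begin{proof}
Let $\wt M\to S\times S$ be the $q$--fold cyclic cover defined by $[\theta_1+\theta_2]$. Since $q$ is odd, each $T_{ij}$ has connected preimage $\wt T_{ij}$. Remove neighborhoods of the four special preimages to get $\wt M_0$. By Lemma~\ref{lem:S4}, this is a branched cover of degree $2q$ of the exterior of four tori in $S^4$.

Write a boundary component of $\wt M_0$ as $S^1_u\times S^1_v\times S^1_w$. Here $u,v$ are coordinates on $\wt T_{ij}$, the $u$--circle covers the marked circle, and the $w$--circle is the meridian. The $u$--circle covers the meridian of the corresponding torus in $S^4$. So the covering of the boundary extends to a map $(S^1_v\times S^1_w)\times D^2_u\to T^2\times D^2$ of the form
\begin{equation}\label{eq:model}
(x,z)\longmapsto(\phi(x),\chi(x)z^e),
\end{equation}
where $\phi$ is a covering homomorphism and $\chi$ is a character.

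Precompose \eqref{eq:model} with a double cover of $D^2_u$ by an annulus, branched at two points of distinct nonzero radii. Use the four resulting pieces to join two copies of $\wt M_0$. This gives a closed manifold $G_q$ and a branched covering of $S^4$ of degree $4q$. The copies are glued by $(u,v,w)\mapsto(-u,v,w)$. Thus $G_q$ is the symplectic sum \cite{Gom95} of $(\wt M,\omega_+)$ and $(\wt M,\omega_-)$ along the special tori.

There are two ramification tori over each nonspecial torus, and at most four in each joining piece, so at most $26$ in all. It remains to make the covering simple without increasing this number.

Near a ramification torus of the form \eqref{eq:model}, replace $z^e$ by $z^e-\epsilon\psi(x)z$, where $\psi$ is a primitive character and the perturbation is cut off away from $z=0$. The ramification is now simple, and occurs along $\{ez^{e-1}=\epsilon\psi(x)\}$. This is one torus, since $\psi$ is primitive. It covers a translate of a subtorus of $T^2\times(\text{circle})$. Using different values of $\epsilon$, we arrange that all the ramification tori cover disjoint embedded tori.

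Suppose that a torus $R$ covers an embedded torus in this way. Let $\psi_1,\psi_2$ be a basis of characters of $R$. For small $\delta>0$, the function $\psi_1+\delta\psi_2$ is injective on each fiber of the covering. Add a small multiple of it, cut off away from $R$, to the normal coordinate of the map. This preserves the local model and makes the map injective on $R$. Apply this to every ramification torus. Also apply it to two parallel copies of $\wt T_{33}$, taken at different radii outside the earlier perturbations. These are the two symplectic tori.
\end{proof}

\subsection{From wrinkles to branching}
Let $Z=(T^2\times D^2)\#(T^2\times D^2)$. Fix a 4-ball in $S^4$ containing $C$, and embed it in $\Int Z$.

\begin{lemma}\label{lem:core}
There is a closed spin symplectic 4-manifold $X'$ with $\sigma(X')=0$ and $\chi(X')>0$, containing disjoint copies of $C$ and of two symplectic tori $T_1,T_2$ of square zero, such that:
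\begin{enumerate}[$(i)$]
\item twisting $C$ by $f^k$ is knot surgery with $K_k$ on a symplectic torus in a cusp neighborhood, away from $T_1$ and $T_2$;
\item there is a map $X'\to T_1\vee T_2$ whose restriction to each $T_i$ is homotopic to the inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a surface bundle over a surface with positive signature \cite{Kod}, and take its fiber sum with the product bundle over $T^2$. The result is symplectic and contains a homologically essential Lagrangian torus, a product of two curves. This torus becomes symplectic after a perturbation \cite[Lemma 1.6]{Gom95}. Pass to a finite cover of the base on which the monodromy preserves a spin structure of the fiber. Then $w_2$ is pulled back from the base, and a further double cover kills it. We have obtained a spin symplectic manifold of signature $16e>0$, with a symplectic torus of square zero.

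Take $E(2e)$, containing $C$ as in Theorem~\ref{thm:gompf}. Along three other fibers, sum it with the manifold just built and with two copies of $(S\times S,\omega_+)$, using $T_{22}$ in each copy. The gluings can be chosen so that the result $X'$ is spin \cite[Proposition 1.2]{Gom95}. Let $T_1,T_2$ be the two copies of $T_{11}$. There is a retraction $S\times S\to T_{11}$ that is constant near $T_{22}$, and this gives $(ii)$.
\end{proof}

Set $\mathcal V=\big(X'\sm\nu(T_1\cup T_2)\big)\#m(S^1\times S^3)$, with $m$ chosen so that $\chi(\mathcal V)=-2=\chi(Z)$. Identify $\partial\mathcal V$ with $\partial Z$ by the orientation-preserving map that is the identity on the tori and reflects the normal circles.

\begin{proposition}\label{prop:wrinkle}
There is a finite collection of embedded, mutually transverse 2-spheres in $\Int Z\sm C$ with the following property. For every orientation-preserving embedding $Z\subseteq S^4$, the identification of collars of $\partial\mathcal V$ and $\partial Z$ extends to a map $\mathcal V\to S^4$ with the local form of a simple covering, branched along these spheres. The map is the identity on $C$. The other components of the preimage of $C$ lie in disjoint 4-balls, each of which is mapped diffeomorphically to its image.
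\end{proposition}

\begin{proof}
Write $\mathcal V^\circ$ and $Z^\circ$ for the complements of $\Int C$. Their boundaries are identified.

\smallskip\noindent\emph{Step 1: a bundle map.}
We have $Z^\circ\simeq T^2\vee T^2\vee S^3\vee S^3$, so $\pi_2(Z^\circ)=0$. By Lemma~\ref{lem:core}$(ii)$, the boundary identification extends over the 3-skeleton of $\mathcal V^\circ$, surjectively on $\pi_1$. The last obstruction lies in
\[H^4(\mathcal V^\circ,\partial\mathcal V^\circ;\pi_3Z^\circ)\cong H_0(\mathcal V^\circ;\pi_3Z^\circ)\cong H_3(Z^\circ),\]
and is the class $[\partial Z^\circ]=0$. So we get a map $\mathcal V^\circ\to Z^\circ$.

The spin structure induced by $X'$ on $\partial Z^\circ$ extends over $Z^\circ$. Choose a framing of $Z^\circ$ inducing it, and transfer this framing to $\partial\mathcal V^\circ$. It extends over the 3-skeleton of $\mathcal V^\circ$. The last obstruction lies in $\pi_3(SO(4))\cong\Z^2$, and is detected by the relative Euler and Pontryagin numbers. These are $\chi(\mathcal V^\circ)-\chi(Z^\circ)$ and $3\sigma(\mathcal V^\circ)-3\sigma(Z^\circ)$, and both vanish. Hence our map is covered by a fiberwise isomorphism of tangent bundles, equal to the differential on a collar.

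\smallskip\noindent\emph{Step 2: wrinkling.}
Given such a bundle map, the wrinkling theorem \cite{EM} (see \cite[4.4.1]{EM2} for equal dimensions) provides a map $\mathcal V^\circ\to Z^\circ$, unchanged on a collar, that is a local diffeomorphism outside finitely many disjoint 4-balls. Near each of these balls it is equivalent to the germ, along the unit ball, of
\[\mathbf w(y,z)=\big(y,\ z^3+3(|y|^2-1)z\big),\qquad (y,z)\in\R^3\times\R.\]
The complement of the balls is connected, so the map preserves orientation there.

\smallskip\noindent\emph{Step 3: replacing a wrinkle.}
The map $\mathbf w$ is $SO(3)$--equivariant, so we work in the half-plane with coordinates $|y|\geq0$ and height. The image of the unit ball is a lens. Choose an invariant 4-ball $\mathcal B$ around the lens, inside the target chart, and let $\mathcal H$ be its quotient half-disk. For $\rho$ slightly larger than $1$, the sphere of radius $\rho$ maps to the arc
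\[z\longmapsto\Big(\sqrt{\rho^2-z^2},\ z\big(3(\rho^2-1)-2z^2\big)\Big),\qquad |z|\le\rho,\]
in $\mathcal H$. This arc has one double point. It cuts off a triangle next to the axis, and a disk bounded by its loop. The inner collar of the sphere maps to the outside of the triangle and to the inside of the loop.

Take the closure of the complement of the triangle in $\mathcal H$, and a separate copy of the disk bounded by the loop. Slit both along a segment from the double point to a point inside the loop, and glue them crosswise. The result is a rectangle that maps to $\mathcal H$ with one simple branch point. Two opposite sides lie on the axis. The other two are the outer arc of $\mathcal H$ and the given immersed arc, with the correct collar.

Rotating gives a map $S^3\times I\to\mathcal B$, branched along one embedded 2-sphere. Cap its outer end with the 4-ball $S^4\sm\Int\mathcal B$. This gives a map from a 4-ball to $S^4$, which we substitute for $\mathbf w$ on the ball of radius $\rho$.

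Do this for each wrinkle, and extend over $C$ by the identity. The domain is still $\mathcal V$, and the new preimages of $C$ lie in the caps. A small perturbation near the ramification spheres puts their images in general position. Only the caps depend on the embedding of $Z$.
\end{proof}

\section{Closed surfaces}\label{sec:closed}

Let $p\colon M\to S^4$ be a connected simple covering whose branch surface $F$ misses $C$. Twisting every lift of $C$ by $f^k$ gives a simple covering $M_k\to S^4_k$, branched along $F$. Since $C$ is simply connected, the groups $\pi_1(M_k)$ and $\pi_1(S^4_k\sm F)$ are canonically independent of $k$. They are generated by loops that miss the corks.

We say that $p$ has \emph{reserve $s$} over a family $(X_k)$ if there are $s$ loops in $M\sm p^{-1}(C)$ that, for every $k$, become the core circles of the summands under some diffeomorphism
\[M_k\cong X_k\#s(S^1\times S^3).\]
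Homotopic links of circles in a 4-manifold are isotopic, and surgery on a core circle removes its summand for either framing. So we may apply Lemma~\ref{lem:tubes} to $t\le s$ of these loops, keeping the tubes away from $C$. The new covering has reserve $s-t$ over the same family.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $q$ be a large odd integer, to be fixed in Step 4. We call a quantity \emph{bounded} if it has a bound independent of $q$, $n$ and the $g_i$.

\smallskip\noindent\emph{Step 1: a large reserve.}
Take two copies of the covering $G_q\to S^4$ from Proposition~\ref{prop:tori}. In each, identify a neighborhood of the first symplectic torus with its image $T^2\times D^2\subseteq S^4$. Form the connected sum of the two bases inside these images. The new base is $S^4$, and it contains $Z$, and hence $C$. Its cover consists of two copies of $G_q$ joined by $4q$ necks. One neck lies in a copy of $Z$ that maps diffeomorphically onto $Z$.

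Replace this copy by the map $\mathcal V\to S^4$ of Proposition~\ref{prop:wrinkle}. We get a connected simple covering with total space
\[M^1\cong X^1\#(4q-1+m)(S^1\times S^3),\]
where $X^1$ is the symplectic sum of $X'$ with two rescaled copies of $G_q$ along $T_1$ and $T_2$. Its branch surface $F^1$ consists of at most $52$ embedded tori outside $Z$, and the fixed spheres inside $Z$.

One lift of $C$ is the cork in $X'$. The others lie in disjoint lifts of 4-balls, so by Theorem~\ref{thm:NS} twisting them changes nothing. Let $T\subseteq M^1$ be the second symplectic torus in one copy of $G_q$. It maps diffeomorphically to a torus $\overline T$ that misses $F^1$ and $Z$.

\smallskip\noindent\emph{Step 2: doubling.}
Each component of $F^1$ is embedded and orientable, so it has trivial normal bundle. Take a second copy of $M^1\to S^4$, and compose it with a small isotopy that pushes $F^1$ along a nowhere zero normal field. Over $\overline T\times D^2$, replace the two copies of $T\times D^2$ by $T\times(\text{annulus})$, where the annulus double covers $D^2$. This forms the symplectic sum $X=X^1\#_TX^1$.

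We have $b^+(X)>1$, since $\sigma(X)=0$ and $\chi(X)>4$. Let $X_k$ be the result of twisting the two corks coming from $X'$. By Lemma~\ref{lem:core}$(i)$, this family satisfies the hypotheses of Lemma~\ref{lem:SW}. Our connected simple covering has degree at least $8q$, and reserve at least $8q-2$ over $(X_k)$. Its branch surface is $\partial(\Phi\times I)$, where $\Phi=F^1\cup\overline T$. We orient it as this boundary.

\smallskip\noindent\emph{Step 3: removing the nodes.}
Any two spheres in $S^4$ have intersection number zero, so the nodes of $\Phi$ can be grouped in pairs of opposite sign. Near a node of $\Phi$, the branch surface consists of four flat disks with disjoint transpositions. Their boundary is the boundary of two untwisted annuli whose cores form a Hopf link. At the paired node we see the mirror image.

Join each pair by a tube of weight four with this cross-section, routed by Lemma~\ref{lem:tubes}. The reserve drops by a bounded amount. The branch surface becomes $F_1=\partial(\Phi'\times I)$, where $\Phi'\times I$ is embedded and $\Phi'$ is obtained from $\Phi$ by adding two annuli for each pair of nodes. The number $\kappa$ of components of $\Phi'$ is bounded, and so is the sum $\lambda$ of their genera. Let $g_0$ be an upper bound for $2\lambda$.

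\smallskip\noindent\emph{Step 4: the Brunnian link.}
Assume that $g_1\ge g_0$. Add split unknotted spheres $F_2,\dots,F_n$ to the branch surface, each acting by a transposition of existing sheets. Each adds one $S^1\times S^3$ summand to the cover. Consider the following ordinary tubes, all chosen away from $C$.
\begin{itemize}
\item For each component of $\Phi'$, take a tube along a fiber $\pt\times I$. Drilling out these fibers turns $\Phi'\times I$ into $\kappa$ disjoint handlebodies, of total genus $2\lambda$.
\item Take $\kappa-1$ tubes that join these handlebodies into one.
\item Take $g_1-2\lambda$ small trivial tubes on $F_1$, and $g_i$ on $F_i$ for $i\ge2$.
\end{itemize}
These tubes produce an unlinked surface link $O$ with genera $g_1,\dots,g_n$. Its handlebodies miss $C$, so $O$ is unlinked in every $S^4_k$.

There are at most $2\kappa+\sum g_i$ tubes. Fix $q$ so large that the degree is at least $24$ and the reserve suffices for Step 3 and for these tubes. Reroute them by Lemma~\ref{lem:tubes}, using the partition $F_1,\dots,F_n$. We obtain an $n$--component surface link $\Sigma\subseteq S^4\sm C$ with the required genera. Let $\Sigma_k$ be this link viewed in $S^4_k\cong S^4$. For some $d$ and $s$ independent of $k$, the link $\Sigma_k$ has a simple covering of degree $d$ with total space $X_k\#s(S^1\times S^3)$.

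Delete the $j$th component of $\Sigma_k$, that is, $F_j$ with its tubes. All the inserted elements lie in $N_j$, so they are trivial in the fundamental group of the complement of $\bigcup_{i\ne j}F_i$. The remaining arcs are therefore homotopic, and hence isotopic, to the original ones. So the sublink is isotopic to a sublink of $O$, and $\Sigma_k$ is Brunnian.

\smallskip\noindent\emph{Step 5: exoticness.}
By Freedman's theorem, $f^k$ extends to a homeomorphism of $C$ \cite{FQ}. This gives a homeomorphism $(S^4_k,\Sigma_k)\to(S^4,\Sigma_0)$ that is the identity outside $C$. We may choose the diffeomorphisms $S^4_k\cong S^4$ to be the identity on a small ball outside $C$. The Alexander trick then shows that all the $\Sigma_k$ are topologically ambiently isotopic.

The complement of a surface link has finitely generated fundamental group. A given link therefore has only finitely many simple coverings of degree $d$, and $h$ is bounded on those for which it is defined. By Lemma~\ref{lem:SW}, each diffeomorphism type of pairs contains $(S^4,\Sigma_k)$ for only finitely many $k$. An infinite subfamily is therefore pairwise exotic.
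\end{proof}

\begin{thebibliography}{HKK+21}

\bibitem[Ada14]{Ada} J.~Adachi. Contact round surgery and symplectic round handlebodies. \emph{Internat. J. Math.} 25, 2014.

\bibitem[Akb11]{Akb} S.~Akbulut. Nash homotopy spheres are standard. In \emph{Proceedings of the G\"okova Geometry-Topology Conference 2010}, 135--144, 2011.

\bibitem[AR16]{AR} S.~Akbulut and D.~Ruberman. Absolutely exotic compact 4-manifolds. \emph{Comment. Math. Helv.} 91:1--19, 2016.

\bibitem[AY13]{AY} S.~Akbulut and K.~Yasui. Cork twisting exotic Stein 4-manifolds. \emph{J. Differential Geom.} 93:1--36, 2013.

\bibitem[Bay26]{Bay} R.~\.I.~Baykur. Surface knots in $S^4$ with aspherical complements. arXiv:2612.07915.

\bibitem[Boy88]{Boy} J.~Boyle. Classifying 1-handles attached to knotted surfaces. \emph{Trans. Amer. Math. Soc.} 306:475--487, 1988.

\bibitem[CP21]{CP} A.~Conway and M.~Powell. Characterisation of homotopy ribbon discs. \emph{Adv. Math.} 391:107960, 2021.

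\bibitem[Eli90]{Eli} Y.~Eliashberg. Topological characterization of Stein manifolds of dimension $>2$. \emph{Internat. J. Math.} 1:29--46, 1990.

\bibitem[EM97]{EM} Y.~Eliashberg and N.~Mishachev. Wrinkling of smooth mappings and its applications I. \emph{Invent. Math.} 130:345--369, 1997.

\bibitem[EM11]{EM2} Y.~Eliashberg and N.~Mishachev. Topology of spaces of S-immersions. arXiv:1108.1270.

\bibitem[FKV88]{FKV} S.~Finashin, M.~Kreck, and O.~Viro. Nondiffeomorphic but homeomorphic knottings of surfaces in the 4-sphere. \emph{Lecture Notes in Math.} 1346:157--198, 1988.

\bibitem[FQ90]{FQ} M.~Freedman and F.~Quinn. \emph{Topology of 4-manifolds}. Princeton University Press, 1990.

\bibitem[FS98]{FS} R.~Fintushel and R.~Stern. Knots, links, and 4-manifolds. \emph{Invent. Math.} 134:363--400, 1998.

\bibitem[GHKP23]{GHKP} G.~Guth, K.~Hayden, S.~Kang, and J.~Park. Doubled disks and satellite surfaces. arXiv:2310.19713.

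\bibitem[Gom95]{Gom95} R.~Gompf. A new construction of symplectic manifolds. \emph{Ann. of Math.} 142:527--595, 1995.

\bibitem[Gom98]{Gom98} R.~Gompf. Handlebody construction of Stein surfaces. \emph{Ann. of Math.} 148:619--693, 1998.

\bibitem[Gom17]{Gom17} R.~Gompf. Infinite order corks. \emph{Geom. Topol.} 21:2475--2484, 2017.

\bibitem[HKK+21]{HKKMPS} K.~Hayden, A.~Kjuchukova, S.~Krishna, M.~Miller, M.~Powell, and N.~Sunukjian. Brunnian exotic surface links in the 4-ball. arXiv:2106.13776.

\bibitem[IP02]{IP} M.~Iori and R.~Piergallini. 4-manifolds as covers of the 4-sphere branched over non-singular surfaces. \emph{Geom. Topol.} 6:393--401, 2002.

\bibitem[Joh79]{Joh} K.~Johannson. \emph{Homotopy equivalences of 3-manifolds with boundaries}. Lecture Notes in Math. 761, 1979.

\bibitem[Kaw89]{Kaw} A.~Kawauchi. Almost identical imitations of $(3,1)$-dimensional manifold pairs. \emph{Osaka J. Math.} 26:743--758, 1989.

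\bibitem[Kod67]{Kod} K.~Kodaira. A certain type of irregular algebraic surfaces. \emph{J. Analyse Math.} 19:207--215, 1967.

\bibitem[LM97]{LM} P.~Lisca and G.~Mati\'c. Tight contact structures and Seiberg--Witten invariants. \emph{Invent. Math.} 129:509--525, 1997.

\bibitem[Mal24]{Mal} O.~Malech. Internal and external stabilization of exotic surfaces in 4-manifolds. arXiv:2409.20249.

\bibitem[Miy23]{Miy} J.~Miyazawa. A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots. arXiv:2312.02041.

\bibitem[Nas12]{Nas} D.~Nash. New homotopy 4-spheres. \emph{Pacific J. Math.} 256:165--176, 2012.

\bibitem[NS22]{NS} P.~Naylor and H.~Schwartz. Gluck twisting roll spun knots. \emph{Algebr. Geom. Topol.} 22, 2022. arXiv:2009.05703.

\bibitem[Ope26]{Ope} OpenAI. A smoothly knotted two-sphere with infinite cyclic knot group. Preprint, 2026; as cited in R.~Torres, arXiv:2607.15062.

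\bibitem[OS00]{OS} P.~Ozsv\'ath and Z.~Szab\'o. Higher type adjunction inequalities in Seiberg--Witten theory. \emph{J. Differential Geom.} 55:385--440, 2000.

\bibitem[Sum71]{Sum} D.~W.~Sumners. Invertible knot cobordisms. \emph{Comment. Math. Helv.} 46:240--256, 1971.

\bibitem[Tau94]{Tau94} C.~Taubes. The Seiberg--Witten invariants and symplectic forms. \emph{Math. Res. Lett.} 1:809--822, 1994; More constraints on symplectic forms from Seiberg--Witten invariants. \emph{Ibid.} 2:9--13, 1995.

\bibitem[Tau01]{Tau01} C.~Taubes. The Seiberg--Witten invariants and 4-manifolds with essential tori. \emph{Geom. Topol.} 5:441--519, 2001.

\end{thebibliography}

\end{document}
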